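\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\diag}{diag}

\title{Sharp algebraic inverse theorems for the quadratic Littlewood--Offord problem, and a proof of Costello's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
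\maketitle

\begin{abstract}
\noindent Let $f$ be a quadratic polynomial in $n$ independent random signs. When can $f$ take a single value with probability much larger than $1/n$? Costello conjectured that this requires $f$ to be close to a product of two linear factors. We prove this conjecture over every subfield of $\CC$, with the threshold $n^{-1+O(1/\log\log n)}$, which is best possible over $\RR$. We also show that the point probabilities are $O(\log n/n)$ if $f$ is far from all quadratic forms of rank at most three, and $O(1/n)$ if it is far from all those of rank at most four. Both bounds are optimal. These results need no assumption on the coefficients, and they improve theorems of Kwan and Sauermann and of Jin, Kwan, Sauermann and Wang.
\end{abstract}

\section{Introduction}

Write $\xi=(\xi_1,\dots,\xi_n)\sim\Rad^n$ for a uniformly random element of $\{-1,1\}^n$, and write $\rho(X)=\sup_z\Pr(X=z)$ for the largest point probability of a random variable $X$. Sharpening an estimate of Littlewood and Offord~\cite{LO}, Erd\H os~\cite{Erd} showed that $\rho(a_1\xi_1+\dots+a_n\xi_n)=O(1/\sqrt n)$ whenever all the $a_i$ are nonzero. The \emph{inverse} theorems of Tao and Vu~\cite{TV} and of Nguyen and Vu~\cite{NV} explain when such a sum has large point probabilities: its coefficients must have additive structure.

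The same questions for a quadratic polynomial $f$ came to prominence through the work of Costello, Tao and Vu~\cite{CTV} on random symmetric matrices. If $f$ has $\Omega(n^2)$ nonzero coefficients, then Costello~\cite{Cos} proved that $\rho(f(\xi))\le n^{-1/2+o(1)}$, and Kwan and Sauermann~\cite{KS25} obtained the optimal bound $O(1/\sqrt n)$ (see \cite{Gre} for the recent extension to all degrees). The inverse problem has been much less well understood. Beyond a coarse structure theorem of Nguyen~\cite{Ngu}, most work has been guided by a conjecture of Costello~\cite[Conjecture~3]{Cos}. Its quadratic case says that for fixed $\eps>0$ and large $n$, either $\rho(f(\xi))\le n^{-1+\eps}$, or $f$ becomes reducible after at most $\eps n^2$ of its coefficients are changed. Costello proved this for bilinear forms.

Kwan and Sauermann~\cite{KS20} made progress for polynomials with bounded coefficients. They showed, for fixed $r\ge3$, that such a polynomial either satisfies
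\begin{equation}\label{eq:KS}
\rho(f(\xi))=O\big((\log n)^{r/2}\,n^{-1+2/(r+2)}\big)
\end{equation}
or is within coefficient $L_1$ distance $\eps n^2$ of a quadratic form of rank less than $r$. For arbitrary coefficients, the strongest previous results are due to Jin, Kwan, Sauermann and Wang~\cite{JKSW}. They proved the bound $n^{-13/24+\eps}$ for polynomials that are far from reducible over $\CC$, and the bound $n^{-1+2/k}$ for polynomials that are far from having rank less than $2k^2$. Grebennikov and Kwan~\cite{GK} proved Costello's conjecture over $\CC$ for polynomials of bounded rank. They also proposed a more general version, in which $bn$ coefficients may be changed and the bound is $b^{-1+\eps}$.

Our first result settles the quadratic case of Costello's conjecture in this general form. Throughout, linear and quadratic \emph{forms} are homogeneous, and may be zero.

\begin{thm}\label{thm:costello}
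There is an absolute constant $C$ with the following property. Let $\FF\su\CC$ be a field, let $f\in\FF[x_1,\dots,x_n]$ be a quadratic polynomial, and let $b\ge3$. Suppose that for $\xi\sim\Rad^n$ we have
\[\rho(f(\xi))>b^{-1+C/\log\log b}.\]
Then there is a product $h$ of two linear forms over $\FF$ such that $f$ and $h$ differ in at most $bn$ coefficients.
\end{thm}

For $\FF=\RR$, it was asked in \cite[Section~8]{KS20} whether one can obtain any exponent better than $1/2$. Our second result concerns rank. It shows that there is no loss in the exponent for any $r\ge3$, and it gives the right order of magnitude for every $r\ge4$.

\begin{thm}\label{thm:rank}
There is an absolute constant $C$ with the following property. Let $\FF$, $f$, $b$ and $\xi$ be as in Theorem~\ref{thm:costello}, let $r\ge3$ be an integer, and suppose that
\[\rho(f(\xi))>\begin{cases}
b^{-1+C/\log\log b}&\text{if }r=3,\\
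C(\log b)/b&\text{if }r=4,\\
C/b&\text{if }r\ge5.
\end{cases}\]
Then there is a quadratic form $h\in\FF[x_1,\dots,x_n]$ of rank less than $r$ such that $f$ and $h$ differ in at most $bn$ coefficients. If the coefficients of $f$ have absolute value at most $1$, then those of $h$ can be taken to have absolute value at most $10$.
\end{thm}

Taking $b=\eps n/11$, we see that Theorem~\ref{thm:rank} improves \eqref{eq:KS} in both main theorems of \cite{KS20}, the one for $L_1$ distance and the one for Hamming distance. In the latter it also removes the restriction on the coefficients.

\subsection{Sharpness}\label{sec:sharp}

Let $b=\eps n$ for a small constant $\eps>0$. Fix $r$, and let $L_1,\dots,L_r$ be the sums of the variables in $r$ disjoint sets of size $2\lfloor n/(2r)\rfloor$. Each $L_j(\xi)/2$ takes each integer value in $[-\sqrt n,\sqrt n]$ with probability $\Omega(1/\sqrt n)$. If $Q$ is a nondegenerate quadratic form in $r$ variables, then the matrix of $Q(L_1,\dots,L_r)$ has $\Omega(n^{2r})$ nonsingular $r\times r$ submatrices, so $\Omega(n^2)$ coefficients must be changed to lower its rank.

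\begin{itemize}
\item For $f=L_1^2+\dots+L_r^2$, the non-negative integer $f(\xi)$ has mean at most $n$, so $\rho(f(\xi))=\Omega(1/n)$. Thus Theorem~\ref{thm:rank} is sharp for each $r\ge5$.
\item For $f=L_1L_2-L_3L_4$ we have $\Pr(f(\xi)=0)=\Omega(\log n/n)$, since $y_1y_2=y_3y_4$ has $\Omega(N^2\log N)$ solutions in positive integers up to $N$. Thus Theorem~\ref{thm:rank} is sharp for $r=4$, and rank five is needed for the bound $O(1/n)$. This polynomial was also considered in \cite{JKSW}.
\item For $f=L_1^2+L_2^2$ we have $\rho(f(\xi))\ge n^{-1+\Omega(1/\log\log n)}$, since some integer below $n$ is a sum of two squares in $n^{\Omega(1/\log\log n)}$ ways. Suppose that a form $h$ of rank at most two differs from $f$ in at most $\eps n^2$ coefficients. We can pick three variables from each $L_j$ so that $f$ and $h$ have the same mixed terms in these six variables. The vanishing of the $3\times3$ minors forces the square terms to agree as well, so $h$ restricts to $x_i^2+x_j^2$ and does not factorise over $\RR$. Thus Theorem~\ref{thm:costello} is sharp for $\FF\su\RR$, up to the value of $C$.
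\end{itemize}

For $r=3$, and for $\FF=\CC$ in Theorem~\ref{thm:costello}, the exponent is optimal but we do not determine the lower-order factor (see Section~\ref{sec:concluding}).

\subsection{Ramsey graphs}

Let $G$ be an $n$-vertex graph whose cliques and independent sets all have size $O(\log n)$. Let $X$ count the edges in a uniformly random set of $k$ vertices, where $k$ and $n-k$ are both $\Omega(n)$. Kwan, Sudakov and Tran~\cite{KST} asked whether $\rho(X)=O(1/n)$. The argument in \cite[Section~2]{KS20} represents $X$ as a mixture of quadratic polynomials in $\Omega(n)$ random signs. For any fixed $r$, it shows that outside an event of exponentially small probability, the polynomial differs in $\Omega(n^2)$ coefficients from every form of rank less than $r$. So Theorem~\ref{thm:rank} with $r=5$ gives $\rho(X)=O(1/n)$. This bound is not new: it was proved by Kwan, Sah, Sauermann and Sawhney~\cite{KSSS}, by a quite different method.

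\subsection{Outline of the paper and the proofs}

As in \cite{KS20}, we begin by decoupling the characteristic function of $f(\xi)$. In Section~\ref{sec:reduce} we then apply H\"older's inequality twice, once to the rows of the coefficient matrix and once to its columns. This replaces the whole matrix by a single nonsingular $r\times r$ submatrix $M$, about whose entries we know nothing.

What remains is to bound an average over a one-parameter family of lattices in $\RR^{2r}$. Such averages were studied by Eskin, Margulis and Mozes~\cite{EMM} and by Buterus, G\"otze, Hille and Margulis~\cite{BGHM}, and G\"otze and Zaitsev~\cite{GZ} applied them to quadratic forms of random sums. Those estimates depend on the quadratic form. In Section~\ref{sec:lattices} we prove one that is uniform in $M$, and this handles $r\ge4$.

In Section~\ref{sec:deduce} we state the remaining lemmas and deduce both theorems. By the case $r=4$, a counterexample to Theorem~\ref{thm:costello} has a coefficient matrix which is essentially a matrix of rank at most three plus a sparse perturbation. If the perturbation contains a large matching, then the characteristic function is negligible outside a few Bohr sets, and on a Bohr set rank two is enough to bound its integral. This is proved in Section~\ref{sec:sparse}. Otherwise, fixing a few variables removes the perturbation. We treat that case in Section~\ref{sec:low}, following the strategy of \cite{GK}. Section~\ref{sec:close} supplies the decomposition of the coefficient matrix.

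\subsection{Notation}

We write $X\ll Y$ for $X=O(Y)$. For a large parameter $N$, we write $X\lessapprox_N Y$ if $X\le N^{O(1/\log\log N)}Y$. We will often use the divisor bound: a nonzero integer of size $N^{O(1)}$ has $\lessapprox_N1$ divisors. From now on $r\le5$, and all implied constants are absolute.

Let $[n]=\{1,\dots,n\}$. For a vector or matrix, $|\cdot|$ denotes the largest absolute value of an entry, and $|\cdot|_2$ denotes the Euclidean norm. The submatrix of $A$ with rows in $I$ and columns in $J$ is $A[I,J]$. The \emph{content} of an integer vector is the greatest common divisor of its entries. For a $1$-periodic set $S\su\RR$, we let $\mu(S)$ be the Lebesgue measure of $S\cap[0,1]$.

Let $\TT=\RR/\ZZ$. We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer (for a vector, the maximum over its entries). Put $e(\theta)=e^{2\pi i\theta}$ and $c(\theta)=|\cos\pi\theta|$, and note that $c(\theta)^2\le\exp(-5\|\theta\|^2)$.

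\section{Reducing to matrices of bounded size}\label{sec:reduce}

To accommodate arbitrary coefficients, we use Fourier analysis on discrete groups. A \emph{random character} of an abelian group $V$ is a homomorphism $\chi\colon V\to\TT$ chosen according to Haar probability measure on the compact dual group. Thus $\E e(\chi(v))$ equals $1$ if $v=0$, and $0$ otherwise. Unless we say otherwise, $V=\CC$, and we apply $\chi$ to vectors and matrices entrywise.

The \emph{coefficient matrix} of a quadratic polynomial $f$ is the symmetric matrix $A$ for which the degree-two part of $f$ is $\frac12x^TAx$. Define $\phi(\chi)=\E_\xi\, e(\chi(f(\xi)/4))$. Fourier inversion gives
\begin{equation}\label{eq:inversion}
\rho(f(\xi))\le\E|\phi(\chi)|.
\end{equation}

A \emph{lazy sign} takes the values $-1,0,1$ with probabilities $1/4,1/2,1/4$. Its characteristic function is $c(\theta)^2$. Given $k\ge1$ and a matrix $\Theta$ with entries in $\TT$, let $\eta,x,y$ be random vectors of the appropriate lengths, with all entries independent. The entries of $\eta$ are lazy signs, and each entry of $x$ and $y$ is a sum of $k$ independent lazy signs. Define
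\begin{align}
\psi_k(\Theta)&=\E e(x^T\Theta\eta)=\E_\eta\prod_ic((\Theta\eta)_i)^{2k}=\E_x\prod_jc((\Theta^Tx)_j)^2,\label{eq:psi}\\
\Psi_k(\Theta)&=\E e(x^T\Theta y)=\E_y\prod_ic((\Theta y)_i)^{2k}=\E_x\prod_jc((\Theta^Tx)_j)^{2k}.\label{eq:Psi}
\end{align}
Both quantities lie in $[0,1]$, and deleting columns of $\Theta$ cannot decrease $\psi_k(\Theta)$.

The next lemma combines the decoupling inequality of \cite[Lemma~3.3]{KS20} with a use of H\"older's inequality that is standard for linear polynomials.

\begin{lem}\label{lem:decouple}
Let $[n]=X\cup Y$ be a partition, let $I_1,\dots,I_{2k}\su X$ be disjoint, and let $J_1,\dots,J_{2k}\su Y$. Then every character $\chi$ satisfies
\[|\phi(\chi)|^2\le\prod_{a=1}^{2k}\psi_k\big(\chi(A[I_a,J_a])\big)^{1/(2k)}.\]
\end{lem}

\begin{proof}
Let $\xi_Y'$ be an independent copy of $\xi_Y$, so that $\eta=(\xi_Y-\xi'_Y)/2$ is a vector of lazy signs. Given $\xi_Y$ and $\xi_Y'$, the difference $(f(\xi_X,\xi_Y)-f(\xi_X,\xi_Y'))/4$ is an affine function of $\xi_X$ with coefficient vector $A[X,Y]\eta/2$. Put $\Theta=\chi(A[X,Y])$. By the Cauchy--Schwarz inequality,
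\[|\phi(\chi)|^2\le\E_{\xi_X}\big|\E_{\xi_Y}e(\chi(f(\xi)/4))\big|^2\le\E_\eta\prod_{i\in X}c((\Theta\eta)_i)\le\E_\eta\prod_{a=1}^{2k}\prod_{i\in I_a}c((\Theta\eta)_i).\]
H\"older's inequality bounds the right-hand side by $\prod_a\psi_k(\Theta[I_a,Y])^{1/(2k)}$. Now delete the columns outside $J_a$ in the $a$-th factor.
\end{proof}

The point of \eqref{eq:psi} is that we can switch to the columns and apply H\"older's inequality again. To exploit this, we use the following notion of robust rank.

\begin{defn}\label{def:robust}
Let $A\in\FF^{n\times n}$ and let $m$ be a positive integer. A set $I\su[n]$ is \emph{$m$-independent} if every nontrivial $\FF$-linear combination of the rows indexed by $I$ has more than $m$ nonzero entries. The matrix $A$ is \emph{$(r,m)$-robust} if there are $m$ disjoint $m$-independent sets of size $r$.
\end{defn}

\begin{lem}\label{lem:compare}
There is an absolute constant $c_0>0$ with the following property. If $A$ is $(r,m)$-robust and $1\le k\le c_0m$, then there are nonsingular matrices $M_1,\dots,M_{2k^2}\in\FF^{r\times r}$ such that every character $\chi$ satisfies
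\[|\phi(\chi)|\le\frac1{2k^2}\sum_{a=1}^{2k^2}\Psi_k(\chi(M_a))^{1/2}.\]
\end{lem}

\begin{proof}
Consider one of the $m$ disjoint $m$-independent sets $I$. Its rows stay linearly independent when any $m$ columns are deleted. So we can greedily find $\lfloor m/r\rfloor$ disjoint sets $J\su[n]\setminus I$ of size $r$ with $A[I,J]$ nonsingular. In a uniformly random partition $[n]=X\cup Y$, with probability at least $2^{-2r-1}$ we have $I\su X$ while at least a $2^{-r-1}$ fraction of these sets $J$ lie in $Y$. If $c_0$ is small, we can therefore fix a partition with $2k$ such sets $I\su X$, each of which has $k$ such sets $J\su Y$.

For each of these $I$, H\"older's inequality and the last expressions in \eqref{eq:psi} and \eqref{eq:Psi} give $\psi_k(\chi(A[I,Y]))\le\prod_J\Psi_k(\chi(A[I,J]))^{1/k}$. By Lemma~\ref{lem:decouple}, $|\phi(\chi)|$ is at most the geometric mean of the $2k^2$ numbers $\Psi_k(\chi(A[I,J]))^{1/2}$, and hence at most their arithmetic mean.
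\end{proof}

Next, we show that a bounded number of complex parameters can be replaced by integers of polynomial size.

\begin{lem}\label{lem:model}
Fix $d$ and a polynomial $P\in\ZZ[x_1,\dots,x_d]$. Let $K\ge2$, let $G\colon\TT^d\to[0,1]$ be $K$-Lipschitz, and let $a\in\CC^d$ satisfy $P(a)\ne0$. Then there is $a'\in\ZZ^d$ with $P(a')\neq0$ and $|a'|\le K^{O(1)}$ such that
\[\Big|\E G(\chi(a))-\int_0^1G(ta')\,dt\Big|\le\frac1K.\]
\end{lem}

Here the implied constant depends on $d$ and $P$, but we only use three choices of these.

\begin{proof}
A Fej\'er mean approximates $G$ uniformly to within $1/(2K)$, using frequencies $\nu\in\ZZ^d$ with $|\nu|\le H=K^{O(1)}$. So it is enough to ensure that for each such $\nu$, we have $\nu\cdot a'=0$ exactly when $\nu\cdot a=0$. Let $U\su\CC^d$ be the common kernel of those $\nu$ with $\nu\cdot a=0$. By Cramer's rule, $U$ has a basis of integer vectors $u_i$ of size $H^{O(1)}$. The product of $P(x)$ and the remaining linear forms $\nu\cdot x$ has some degree $D\le H^{O(1)}$, and it does not vanish at $a\in U$. It is therefore nonzero at some point $a'=\sum_in_iu_i$ with integers $0\le n_i\le D$.
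\end{proof}

We will apply this lemma to the function $\Psi_k^{1/2}$ on $\TT^{r\times r}$. This function is $O(k^2)$-Lipschitz, because it is the $L^2$ norm (with respect to $y$) of $\prod_ic((\Theta y)_i)^k$, and $|y|\le k$. Finally, we record a standard consequence of orthogonality.

\begin{lem}\label{lem:parseval}
Let $\chi$ be a random character of $V$, and let $\mathcal E$ be an event of positive probability. Then at most $4/\Pr(\mathcal E)$ elements $v\in V$ satisfy $\E[\|\chi(v)\|^2\mid\mathcal E]\le1/100$.
\end{lem}

\begin{proof}
Each such $v$ has $\E[\cos2\pi\chi(v)\mid\mathcal E]\ge1/2$. So any finite set $P$ of them satisfies $|P|=\E|\sum_{v\in P}e(\chi(v))|^2\ge\Pr(\mathcal E)|P|^2/4$.
\end{proof}

\section{A uniform estimate for families of lattices}\label{sec:lattices}

The goal of this section is the following lemma.

\begin{lem}\label{lem:high}
Let $k\ge2$ and let $M\in\CC^{r\times r}$ be nonsingular. Then $\E\Psi_k(\chi(M))^{1/2}$ is $O(\log k/k)$ if $r=4$, and is $O(1/k)$ if $r=5$.
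\end{lem}

By Lemma~\ref{lem:model} with $P=\det$, it suffices to bound $\int_0^1\Psi_k(tM)^{1/2}\,dt$ for a nonsingular \emph{integer} matrix $M$. Fix such an $M$, of any size $r\le5$. For $N\ge1$ and $t\in\RR$, define linear maps on $\RR^r\times\RR^r$ by
\[u_t(y,z)=(y,z+tMy),\qquad g_N(y,z)=(y/N,Nz).\]
The lattice $\Lambda_{N,t}=g_Nu_t\ZZ^{2r}$ has covolume $1$ and is $1$-periodic in $t$.

A sum of $k$ lazy signs equals $j$ with probability $O(k^{-1/2}e^{-j^2/(2k)})$. So for $N=\sqrt k$, equation \eqref{eq:Psi} gives
\begin{equation}\label{eq:theta}
\Psi_k(tM)\ll N^{-r}\sum_{v\in\Lambda_{N,t}}e^{-|v|_2^2/2}\ll N^{-r}\,\big|\Lambda_{N,t}\cap[-1,1]^{2r}\big|.
\end{equation}
For the second step, note that by taking differences, no unit cube contains more lattice points than $[-1,1]^{2r}$ does.

For a rational subspace $W\su\RR^{2r}$, let $D_W(N,t)$ be the covolume of $g_Nu_t(W\cap\ZZ^{2r})$ in its span. This equals $1$ for $W=\{0\}$ and for $W=\RR^{2r}$. We need the standard inequality
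\begin{equation}\label{eq:submod}
D_{W\cap W'}D_{W+W'}\le D_WD_{W'}
\end{equation}
(see \cite[Lemma~5.6]{EMM}). Put $\beta_q=q(2r-q)/r$, so that $\min(q,2r-q)\le\beta_q\le r$. Let $\Phi(N,t)$ be the least number $\Phi\ge1$ such that $D_W(N,t)\ge\Phi^{-\beta_{\dim W}}$ for all $W$. This is a variant of the height function of \cite{EMM}, with exponents as in the work of Benoist and Quint~\cite{BQ}.

\begin{lem}\label{lem:nondiv}
We have $\Phi(N,t)\le N$, and $\mu\{t:\Phi(N,t)>Z\}\ll Z^{-2}$ for all $N,Z\ge1$.
\end{lem}

It is essential that the implied constant does not depend on $M$.

\begin{proof}[Proof of Lemma~\ref{lem:high} given Lemma~\ref{lem:nondiv}]
Let $N=\sqrt k$, and let $g_Nu_tW$ be the span of $\Lambda_{N,t}\cap[-1,1]^{2r}$. The lattice in this subspace has a fundamental domain of bounded diameter. Comparing volumes, we find that $|\Lambda_{N,t}\cap[-1,1]^{2r}|\ll1/D_W(N,t)\le\Phi(N,t)^r$. Hence
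\[\int_0^1\Psi_k(tM)^{1/2}\,dt\ll N^{-r/2}\int_0^1\Phi(N,t)^{r/2}\,dt\ll N^{-r/2}\sum_{1\le2^j\le N}2^{j(r/2-2)}.\]
This is $O(N^{-2}\log N)$ for $r=4$ and $O(N^{-2})$ for $r=5$.
\end{proof}

Like the non-divergence theorem of Kleinbock and Margulis~\cite{KM}, Lemma~\ref{lem:nondiv} relies on the Remez inequality. This says that if $p$ is a real polynomial of degree at most $i$ (where $i\ge1$) and $I$ is a bounded interval, then the set of $t\in I$ with $|p(t)|<\delta\sup_I|p|$ has measure at most $4\delta^{1/i}|I|$. The idea is to take a subspace of small covolume and decrease $N$ until it has to compete with another subspace of the same dimension. At that point, \eqref{eq:submod} shows that $\Phi$ is unexpectedly large.

\begin{proof}[Proof of Lemma~\ref{lem:nondiv}]
Let $W$ be a rational subspace of dimension $q$, where $0<q<2r$. Write $d=\min(q,2r-q)$ and $\beta=\beta_q$. Let $w$ be the wedge product of a basis of $W\cap\ZZ^{2r}$, so that $D_W(N,t)=|g_Nu_tw|_2$. For $0\le i\le d$, let $w_i(t)$ be the component of $u_tw$ along those wedges of standard basis vectors which involve exactly $i+\max(0,q-r)$ of the $z$-coordinates. Each power of $t$ trades a $y$-coordinate for a $z$-coordinate. So $w_i$ is a polynomial of degree at most $i$, and
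\begin{equation}\label{eq:D}
D_W(N,t)^2=\sum_{i=0}^dN^{2(2i-d)}|w_i(t)|_2^2.
\end{equation}
For the least $i$ with $w_i(0)\ne0$, the polynomial $w_i$ is a constant integer vector. Hence $D_W(N,t)\ge N^{-d}\ge N^{-\beta}$, which proves that $\Phi(N,t)\le N$.

For the second assertion, we may now assume that $2\le Z<N$. Put $N_j=N/2^j$ and $Z_j=Z/2^{j+1}$, and let $J$ be the largest integer with $Z_J\ge1$. For $0\le j\le J$ we have $N_j\ge1$, and we define open subsets of $\RR$ by
\[S(W)=\{t:D_W(N,t)<Z^{-\beta}\},\qquad S_j(W)=\{t:D_W(N_j,t)<Z_j^{-\beta}\}.\]
By \eqref{eq:D}, halving $N$ multiplies $D_W$ by at most $2^d\le2^\beta$. So $S(W)\su S_0(W)\su\dots\su S_J(W)$.

\begin{claim}\label{claim:local}
Every connected component $I$ of $S_j(W)$ is bounded, and $I\cap S(W)$ has measure $O(4^{-j}|I|)$.
\end{claim}

\begin{proof}
If $I$ is unbounded, then every $w_i$ is constant, so $W$ is invariant under the maps $u_t$. Thus $(0,My)\in W$ whenever $(y,z)\in W$. As $M$ is nonsingular, $W$ meets $\{y=0\}$ in dimension at least $q/2$. It follows that $w_i=0$ for $i<d/2$, and so $D_W(N_j,t)\ge1$ for all $t$. This contradicts $S_j(W)\neq\emptyset$.

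Now suppose that $I$ meets $S(W)$, and put $p_i=Z^\beta N^{2i-d}w_i$. On $S(W)$ we have $|p_i|_2<1$ for all $i$. In particular, this holds for the constant $p_0$. At an endpoint $t_0$ of $I$ we have $D_W(N_j,t_0)=Z_j^{-\beta}\ge2\cdot2^{jd}Z^{-\beta}$, which by \eqref{eq:D} means that
\[\sum_{i=0}^d16^{-ij}|p_i(t_0)|_2^2\ge4.\]
So for some $i\ge1$, some coordinate of $p_i(t_0)$ has absolute value $\Omega(4^{ij})$. Apply the Remez inequality to this coordinate.
\end{proof}

Keep $q$ fixed. For $0\le j\le J$, let $O_j$ be the set of points lying in $S_j(W)$ for at least two different subspaces $W$ of dimension $q$. Let $O_{J+1}=\RR$. These sets are $1$-periodic, since $D_W(N,t+1)=D_{u_1W}(N,t)$.

\begin{claim}\label{claim:cover}
We have $\mu\big(\bigcup_{\dim W=q}S(W)\big)\ll\sum_{j=0}^{J+1}4^{-j}\mu(O_j)$.
\end{claim}

\begin{proof}
For $0\le j\le J$, let $\mathcal I_j$ be the set of pairs $(W,I)$ in which $I$ is a component of $S_j(W)$ with $I\not\su O_j$ and $I\su O_{j+1}$. Among any three intervals with a common point, one is covered by the other two. Since no interval in $\mathcal I_j$ is contained in $O_j$, each real number lies in at most two of them. Integer translations act freely on $\mathcal I_j$. So, summing over one pair from each orbit, we have $\sum|I|\le2\mu(O_{j+1})$. By Claim~\ref{claim:local}, the periodic set $E_j=\bigcup_{(W,I)\in\mathcal I_j}(I\cap S(W))$ satisfies $\mu(E_j)\ll4^{-j}\mu(O_{j+1})$.

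It remains to check that every $t\in S(W)\setminus O_0$ lies in some $E_j$. Let $I_0\su\dots\su I_J$ be the components of $S_0(W),\dots,S_J(W)$ containing $t$, and take the largest $j\le J$ with $I_j\not\su O_j$. Then $I_j\su O_{j+1}$, so $(W,I_j)\in\mathcal I_j$.
\end{proof}

\begin{claim}\label{claim:overlap}
Let $\gamma=1/r^2$. If $j\le J$ and $t\in O_j$, then $\Phi(N_j,t)>Z_j^{1+\gamma}$.
\end{claim}

\begin{proof}
Suppose that $t\in S_j(W)\cap S_j(W')$, where $\dim(W+W')=q+s$ with $s\ge1$. We have $\beta_{q-s}+\beta_{q+s}=2\beta-2s^2/r\le2\beta(1-\gamma)$. So \eqref{eq:submod} gives $\Phi(N_j,t)^{-2\beta(1-\gamma)}<Z_j^{-2\beta}$, and the claim follows.
\end{proof}

To finish, fix $N^*\ge1$, and let $G$ be the supremum of $Z^2\mu\{t:\Phi(N,t)>Z\}$ over $1\le N\le N^*$ and $Z\ge1$. This is finite because $\Phi\le N^*$. The set $\{t:\Phi(N,t)>Z\}$ is the union of all the sets $S(W)$. Applying the last two claims for each $q$, we obtain
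\[Z^2\mu\{t:\Phi(N,t)>Z\}\ll1+\sum_{j=0}^J\min\big(Z_j^2,\;GZ_j^{-2\gamma}\big)\ll T^2+GT^{-2\gamma}\]
for any $T\ge1$. Taking $T$ to be a large constant gives $G\le O(1)+G/2$. Hence $G=O(1)$, independently of $N^*$ and $M$.
\end{proof}

\section{Deducing the main theorems}\label{sec:deduce}

We need four more lemmas, whose proofs are deferred. The first describes the matrices that are not robust, and is proved in Section~\ref{sec:close}.

\begin{lem}\label{lem:close}
Let $A\in\FF^{n\times n}$ be a symmetric matrix which is not $(r,m)$-robust. Then there are a set $V\su[n]$ with $n-|V|=O(m)$ and a symmetric matrix $L\in\FF^{V\times V}$ of rank less than $r$, such that $|L|\le r|A|$ and each row of $A[V,V]-L$ has $O(m)$ nonzero entries.
\end{lem}

The next two lemmas are proved in Section~\ref{sec:sparse}. The first says that a diagonal perturbation of a low-rank matrix confines the relevant characters to a few Bohr sets. The second is a substitute for Lemma~\ref{lem:high} on a Bohr set, and it only needs rank two.

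\begin{lem}\label{lem:bohr}
Let $k$ be large and let $R=\lceil(\log k)^2\rceil$. Let $B=L+\diag(s_1,\dots,s_R)\in\CC^{R\times R}$, where $L$ has rank at most three. Then with probability at least $1-1/k$, either $\psi_k(\chi(B))<k^{-4}$, or $\|\chi(s_i)\|\le(\log k)^2/\sqrt k$ for some $i$.
\end{lem}

\begin{lem}\label{lem:two}
Let $k$ be large, let $M\in\CC^{2\times2}$ be nonsingular, and let $s\in\CC\setminus\{0\}$. Then
\[\E\Big[\Psi_k(\chi(M))^{1/2}\,\one_{\|\chi(s)\|\le1/(2\sqrt k)}\Big]\lessapprox_k\frac1k.\]
\end{lem}

The last lemma, proved in Section~\ref{sec:low}, deals with polynomials whose rank is exactly two or three.

\begin{lem}\label{lem:low}
Let $d\in\{2,3\}$, and let $Q$ be a nondegenerate quadratic form on $\FF^d$ which is not a product of two linear forms over $\FF$. Suppose that the list $\ell_1,\dots,\ell_n\in\FF^d$ contains $m$ disjoint bases, where $m$ is large. Then for all $c_1,\dots,c_n\in\FF$,
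\[\rho\Big(Q\Big(\sum_i\xi_i\ell_i\Big)+\sum_ic_i\xi_i\Big)\lessapprox_m\frac1m.\]
\end{lem}

\begin{proof}[Proof of Theorems~\ref{thm:costello} and~\ref{thm:rank}]
By taking $C$ large, we may assume that $b$ is large. We may also assume that $r\le5$. Let $A$ be the coefficient matrix of $f$, and let $m=\lfloor c_1b\rfloor$ for a small absolute constant $c_1>0$.

In every case we will take $h$ to be the form with coefficient matrix $L[V',V']$, where $V$ and $L$ come from Lemma~\ref{lem:close} with a parameter at most $m$, and $V'\su V$ omits $O(m)$ further indices. Such an $h$ differs from $f$ in $O(mn)$ coefficients, which is at most $bn$ for small $c_1$. If the coefficients of $f$ have absolute value at most $1$, then $|A|\le2$, so those of $h$ have absolute value at most $10$.

By \eqref{eq:inversion} and Lemmas~\ref{lem:compare} and~\ref{lem:high}, for every large integer $m'$ we have
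\begin{equation}\label{eq:robust}
\rho(f(\xi))\ll\begin{cases}(\log m')/m'&\text{if $A$ is $(4,m')$-robust},\\ 1/m'&\text{if $A$ is $(5,m')$-robust}.\end{cases}
\end{equation}
So in the cases $r=4,5$ of Theorem~\ref{thm:rank}, the matrix $A$ is not $(r,m)$-robust, and Lemma~\ref{lem:close} provides $h$. A product of two linear forms has rank at most two, so the case $r=3$ will follow once we prove Theorem~\ref{thm:costello} with $h$ as above.

Suppose then that $\rho(f(\xi))>b^{-1+C/\log\log b}$. We may assume that $A$ is $(2,m)$-robust, because otherwise Lemma~\ref{lem:close} gives a form of rank at most one, which factorises. Let $k=\lfloor m/(\log m)^3\rfloor$. By \eqref{eq:robust}, $A$ is not $(4,k)$-robust. Take $V$ and $L$ from Lemma~\ref{lem:close}, so that $L$ has rank at most three. Let $G$ be the graph on $V$ whose edges are the pairs $i\ne j$ with $A_{ij}\neq L_{ij}$. It has maximum degree $O(k)$.

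\medskip\noindent\textbf{Case 1:} $G$ has a matching with $m$ edges.

Let $X$ consist of one endpoint of each edge of the matching, let $Y=[n]\setminus X$, and let $R=\lceil(\log k)^2\rceil$. Since $kR=o(m)$, we can greedily select $2k$ disjoint submatchings of size $R$, each of which is induced in $G$. Let $I_a\su X$ and $J_a\su Y$ be the two sides of the $a$-th one. With suitable orderings, $B_a=A[I_a,J_a]$ is the sum of $L[I_a,J_a]$ and a diagonal matrix with nonzero diagonal entries.

If $|\phi(\chi)|\ge1/k$, then Lemma~\ref{lem:decouple} shows that $\psi_k(\chi(B_a))\ge k^{-4}$ for at least half of the indices $a$. Together with Lemma~\ref{lem:bohr}, this gives
\[\E|\phi(\chi)|\le\frac1k+2\max_a\E\big[|\phi(\chi)|\one_{\psi_k(\chi(B_a))\ge k^{-4}}\big]\le\frac3k+2R\sup_{s\ne0}\E\big[|\phi(\chi)|\one_{\|\chi(s)\|\le(\log k)^2/\sqrt k}\big].\]
Now use that $A$ is $(2,m)$-robust, and apply Lemmas~\ref{lem:compare} and~\ref{lem:two} with $\lfloor k/(4(\log k)^4)\rfloor$ in place of $k$. We obtain $\rho(f(\xi))\lessapprox_b1/b$, which is a contradiction for large $C$.

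\medskip\noindent\textbf{Case 2:} $G$ has no matching with $m$ edges.

Delete the vertices of a maximal matching from $V$, so that $A$ and $L$ agree off the diagonal on what remains. Then, as long as deleting at most $3m$ further indices lowers the rank of the corresponding principal submatrix of $L$, delete them. This happens at most three times. Let $V'$ be the final set, let $h$ be the form with coefficient matrix $L[V',V']$, and let $d\le3$ be its rank.

Suppose that $h$ is not a product of two linear forms over $\FF$. Then $d\in\{2,3\}$, and $h(x)=Q(\sum_{i\in V'}x_i\ell_i)$ for some $Q$ as in Lemma~\ref{lem:low}. The vectors $\ell_i$ still span $\FF^d$ after any $3m$ of them are deleted, so they contain $m$ disjoint bases. Once we condition on the signs outside $V'$, the difference $f(\xi)-h(\xi)$ is an affine function of the remaining signs, since $\xi_i^2=1$. So Lemma~\ref{lem:low} gives $\rho(f(\xi))\lessapprox_b1/b$, which is again a contradiction.
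\end{proof}

\section{Lemmas on sparse perturbations}\label{sec:sparse}

\subsection{Proof of Lemma~\ref{lem:bohr}}

We will isolate some $s_i$ using a short combination of columns and a short combination of rows. The rows are found using a maximal dissociated set, a device familiar from \cite{TV}.

\begin{proof}[Proof of Lemma~\ref{lem:bohr}]
Let $\ell=\lceil5\log_2k\rceil$ and $\delta=(\log k)^2/\sqrt k$. Let $\mathcal H$ be the set of nonzero vectors in $\{-1,0,1\}^R$ with at most $\ell$ nonzero entries, so $|\mathcal H|\le(3R)^\ell$. For $\eta\in\mathcal H$, let $\mathcal E_\eta$ be the event that $\sum_i\|\chi((B\eta)_i)\|\le\delta$. Call $\eta$ \emph{popular} if $\Pr(\mathcal E_\eta)\ge p:=k^{-1}(3R)^{-\ell}$. With probability at least $1-1/k$, the event $\mathcal E_\eta$ holds only for popular $\eta$. We show that the conclusion of the lemma holds for all such $\chi$.

On $\mathcal E_\eta$, every subset sum $v$ of the entries of $B\eta$ has $\|\chi(v)\|\le\delta\le1/10$. So if $\eta$ is popular, Lemma~\ref{lem:parseval} shows that there are at most $4/p$ distinct such sums. Since $L\eta$ differs from $B\eta$ in at most $\ell$ entries, the entries of $L\eta$ have at most $2^{\ell+2}/p$ distinct subset sums.

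Choose a basis for the span of the vectors $L\eta$ with $\eta$ popular, from among these vectors. It has at most three elements. Let $v_1,\dots,v_R$ be the rows of the matrix that has this basis as its columns. Then $v_1,\dots,v_R$ have at most $(2^{\ell+2}/p)^3$ distinct subset sums. Let $I\su[R]$ be maximal such that the subset sums of $(v_i)_{i\in I}$ are all distinct. Then $|I|=O(\log k\log\log k)$, so there is a set $J\su[R]\setminus I$ of size $\ell$. By maximality, for each $j\in J$ we can write $v_j=\sum_{i\in I}\epsilon_{ij}v_i$ with $\epsilon_{ij}\in\{-1,0,1\}$. Consequently
\begin{equation}\label{eq:rowrel}
(L\eta)_j=\sum_{i\in I}\epsilon_{ij}(L\eta)_i\qquad\text{for all popular }\eta.
\end{equation}

Now suppose that $\psi_k(\chi(B))\ge k^{-4}$. This remains true when we keep only the columns in $J$. A vector of $\ell$ lazy signs is zero with probability at most $k^{-5}$. So by \eqref{eq:psi}, some $\eta\in\mathcal H$ supported on $J$ satisfies $\prod_ic(\chi((B\eta)_i))^{2k}\ge k^{-5}$. Then $\sum_i\|\chi((B\eta)_i)\|^2\le(\log k)/k$, and the Cauchy--Schwarz inequality shows that $\mathcal E_\eta$ holds. In particular, $\eta$ is popular. Take $j\in J$ with $\eta_j\ne0$. As $\eta$ vanishes on $I$, equation \eqref{eq:rowrel} gives
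\[s_j\eta_j=(B\eta)_j-\sum_{i\in I}\epsilon_{ij}(B\eta)_i.\]
Hence $\|\chi(s_j)\|\le\delta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:two}}

We use two standard facts about a lattice $\Gamma$ and an origin-symmetric convex body $\mathcal K$ in the plane.
\begin{itemize}
\item[(a)] Either $\Gamma\cap\mathcal K$ lies on a line through the origin, or $|\Gamma\cap\mathcal K|\ll\operatorname{area}(\mathcal K)/\det\Gamma$. This is an inequality of Blichfeldt.
\item[(b)] Some line through the origin contains $\Omega(|\Gamma\cap\mathcal K|^{1/2})$ points of $\Gamma\cap\mathcal K$. Indeed, if $\lambda$ is the first minimum, then $|\Gamma\cap\mathcal K|\le(2/\lambda+1)^2$ by packing, while $\mathcal K$ contains $2\lfloor1/\lambda\rfloor+1$ multiples of a shortest vector.
\end{itemize}
Also, for $d\le3$ and $v\in\ZZ^d$, integrating $\prod_i|\sum_{0\le u\le N/10}e(utv_i)|^2$ over $t\in[0,1]$ shows that
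\begin{equation}\label{eq:fejer}
\mu\{t:\|tv\|\le1/N\}\ll N^{-d}\,\big|\{x\in\ZZ^d:|x|\le N/10,\ x\cdot v=0\}\big|.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $N=\sqrt k$, and write $\lessapprox$ for $\lessapprox_N$. Bound the indicator function by a piecewise linear function supported on $\{\theta:\|\theta\|\le1/N\}$, and apply Lemma~\ref{lem:model} with $P=s\det M$. This reduces us to the case where $s$ and the entries of $M$ are integers of size $N^{O(1)}$. Dividing by a common factor does not change the distribution of $(tM,ts)$ modulo $1$, so we may assume that these five integers have no common factor and that $s>0$. Define
\[T=\{t\in[0,1]:\|ts\|\le1/N\},\qquad Y(t)=\{y\in\ZZ^2:|y|\le N,\ \|tMy\|\le1/N\}.\]
By \eqref{eq:theta}, it suffices to prove that
\begin{equation}\label{eq:goal}
\int_T|Y(t)|^{1/2}\,dt\lessapprox1/N.
\end{equation}

A \emph{relation} for $y\in\ZZ^2$ is a vector $(x,l)\in\ZZ^2\times\ZZ$ with $|(x,l)|\le N/10$ and $x^TMy+ls=0$. Call $y$ \emph{rigid} if it has two linearly independent relations. In particular, $y=0$ is rigid. Let $Y_1(t)$ and $Y_2(t)$ be the sets of rigid and non-rigid elements of $Y(t)$. We prove \eqref{eq:goal} for each of them separately.

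\begin{claim}\label{claim:rigid}
We have $\int_T|Y_1(t)|^{1/2}\,dt\lessapprox1/N$.
\end{claim}

\begin{proof}
Fix $t\in T$, and let $j$ be the integer nearest to $ts$. For $y\in Y_1(t)$, let $z$ be the integer vector nearest to $tMy$. Every relation for $y$ is orthogonal to $t(My,s)$, so its inner product with $(z,j)$ is an integer of absolute value at most $3/10$, and is therefore zero. By rigidity, $(z,j)$ is parallel to $(My,s)$. That is, $z=(j/s)My$. Thus $Y_1(t)\su\Gamma\cap\mathcal K$, where
\[\Gamma=\{y\in\ZZ^2:(j/s)My\in\ZZ^2\},\qquad\mathcal K=\{y\in\RR^2:|y|\le N,\ |(t-j/s)My|\le1/N\}.\]
By (b), there is a primitive $y_0\in\ZZ^2$ such that $uy_0\in\Gamma\cap\mathcal K$ for $\Omega(|Y_1(t)|^{1/2})$ integers $u$. The content $g$ of $My_0$ divides $\det M$. Each of these $u$ satisfies $jug/s\in\ZZ$ and $|(t-j/s)ug|\le1/N$. Hence
\[|Y_1(t)|^{1/2}\ll\sum_{g\mid\det M}\ \sum_{|u|\le N}\one_{\|tug\|\le1/N}.\]
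By \eqref{eq:fejer}, the integral of the inner sum over $T$ is $O(N^{-2})$ times the number of integer solutions of $xug+ls=0$ with $|x|,|u|,|l|\le N$. There are $O(N)$ solutions with $l=0$, and $\lessapprox1$ for each $l\neq0$ by the divisor bound. Finally, there are $\lessapprox1$ choices of $g$.
\end{proof}

For non-rigid $y$, let $\nu(y)$ be the least value of $|(x,l)|$ over its nonzero relations, and put $\nu(y)=N$ if it has none.

\begin{claim}\label{claim:nonrigid}
For $1\le X\le N$, there are $\lessapprox NX$ non-rigid vectors $y$ with $|y|\le N$ and $X/2<\nu(y)\le X$.
\end{claim}

\begin{proof}
We may assume that $X\le N/10$ and that there is at least one such $y$. The integer vectors orthogonal to $(My,s)$ form a lattice of rank two and covolume $O(N|M|+s)$. Its successive minima exceed $X/2$ and $N/10$. So Minkowski's second theorem shows that
\begin{equation}\label{eq:height}
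X\ll|M|\qquad\text{or}\qquad NX\ll s.
\end{equation}

Only $O(NX)$ vectors $y$ with $|y|\le N$ have content greater than $N/X$, and we discard these. Each remaining $y$ has a nonzero relation $(x,l)$ with $|(x,l)|\le X$, and $x\ne0$ because $s\neq0$. Fix $x$, let $v=M^Tx\ne0$, and let $g_x=\gcd(v_1,v_2,s)$. The corresponding vectors $y$ lie in the lattice $\{y:v\cdot y\equiv0\pmod s\}$, which has index $s/g_x$. They also lie in the body $\{y:|y|\le N,\ |v\cdot y|\le Xs\}$, which has area $O(N\min(N,Xs/|v|))$. If they lie on a line through the origin, then there are at most $2N/X$ of them, by the restriction on the content. So by (a), their number is
\[O\Big(\frac NX+\frac{NX}{\sigma(x)}\Big),\qquad\text{where }\sigma(x)=\frac{\max(Xs/N,|M^Tx|)}{g_x}.\]
There are $O(X^2)$ choices of $x$, so it remains to show that $\sum_{0<|x|\le X}1/\sigma(x)\lessapprox1$.

Note that $1\le\sigma(x)\le N^{O(1)}$. By the divisor bound and a dyadic decomposition, it suffices to show that for each $g\mid s$ and $H\ge1$, there are $O(H)$ vectors $x$ with $0<|x|\le X$, $g_x=g$ and $\sigma(x)\le H$. We may assume that there is one, so $gH\ge Xs/N$. These vectors lie in the lattice $\{x:M^Tx\equiv0\pmod g\}$. Since the entries of $M$ have no factor in common with $g$, the Smith normal form shows that this lattice has index at least $g$. They also lie in the body $\{x:|x|\le X,\ |M^Tx|\le gH\}$, whose area is $O(\min(X^2,XgH/|M|))$. In either case of \eqref{eq:height}, this area is $O(gH)$. So by (a) we are done, unless the vectors $x$ lie on a line through the origin. In that case the vectors $M^Tx/g$ are distinct collinear integer points of $[-H,H]^2$, and again there are $O(H)$ of them.
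\end{proof}

The relations of a non-rigid $y$ are collinear, so there are $O(N/\nu(y))$ of them. By \eqref{eq:fejer} with $v=(My,s)$, and by Claim~\ref{claim:nonrigid},
\[\int_T|Y_2(t)|\,dt\ll N^{-2}\sum_{\substack{|y|\le N\\ y\text{ non-rigid}}}\frac1{\nu(y)}\lessapprox\frac1N.\]
As $T$ has measure $2/N$, the Cauchy--Schwarz inequality gives $\int_T|Y_2(t)|^{1/2}\,dt\lessapprox1/N$. Together with Claim~\ref{claim:rigid}, this proves \eqref{eq:goal}.
\end{proof}

\section{Anti-concentration for polynomials of low rank}\label{sec:low}

In this section we prove Lemma~\ref{lem:low}. Following Grebennikov and Kwan~\cite{GK}, we factor out the directions in which the random sum is very spread out, and compare what is left with a uniformly random point of a box. Over $\CC$, their results already give the bound $m^{-1+o(1)}$. We give a complete argument because we need arbitrary subfields and an explicit error term. The arithmetic input is classical.

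\begin{lem}\label{lem:count}
Let $d$ and $Q$ be as in Lemma~\ref{lem:low}, and let $g\in\FF[y_1,\dots,y_d]$ be a quadratic polynomial with degree-two part $Q$. Then for large $N$, the number of zeros of $g$ in $\ZZ^d\cap[-N,N]^d$ is $\lessapprox_N N^{d-2}$.
\end{lem}

\begin{proof}
First consider any polynomial $g(y)=Q_0(y-a)+\kappa$ in two variables, where $Q_0$ is nondegenerate and $\kappa\ne0$. It defines an irreducible conic. If it has five zeros in the box, then they determine $g$ up to a scalar, so by Cramer's rule we may assume that $g$ has integer coefficients of size $N^{O(1)}$. Completing squares maps the zeros injectively to integer solutions of $u^2-Dv^2=E$, where $D,E\neq0$ and all four integers have size $N^{O(1)}$. There are $\lessapprox_N1$ such solutions. If $D$ is a square, this follows by factorising. Otherwise, the number of integral ideals of norm $|E|$ in $\QQ(\sqrt D)$ is at most the number of divisors of $E$, and each has $O(\log N)$ generators of the relevant size.

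If $d=2$, it only remains to consider $g(y)=Q(y-a)$ with $a\in\FF^2$. Since $Q$ does not factorise over $\FF$, the only zero of $g$ in $\FF^2$ is $a$.

If $d=3$, then the dual form of $Q$ is nonzero at a standard basis vector or at a sum of two of them. So after a unimodular change of variables with bounded entries, $Q_0=Q(y_1,y_2,0)$ is nondegenerate. For each value of $y_3$ we get a polynomial in $y_1,y_2$ of the above shape, with a constant $\kappa(y_3)$. As $Q$ is nondegenerate, $\kappa$ is a polynomial of degree exactly two. The at most two slices with $\kappa(y_3)=0$ contain $O(N)$ zeros, and every other slice contains $\lessapprox_N1$ zeros.
\end{proof}

Now consider the setting of Lemma~\ref{lem:low}. Let $V=\FF^{d+1}$ and $a_i=(\ell_i,c_i)\in V$. We call the index sets of the $m$ disjoint bases \emph{blocks}. For a family $\cB$ of blocks, let $X_\cB=\sum_{I\in\cB}\sum_{i\in I}\xi_ia_i$. The next lemma is a weak inverse theorem, proved by the Fourier-analytic method of Hal\'asz~\cite{Hal} and Nguyen and Vu~\cite{NV}.

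\begin{lem}\label{lem:step}
Let $\pi\colon V\to V'$ be a linear map, and let $\cB$ be a family of at least $\sqrt m$ blocks such that $\rho:=\rho(\pi(X_\cB))\ge m^{-K}$, where $K=10^5$. Then there are a family $\cB'\su\cB$ with $|\cB'|\ge|\cB|/(\log m)^3$ and a set $P\su V'$ with $|P|\le8/\rho$ such that
\[\Pr\Big(\pi\Big(X_{\cB''}-\sum_{i\in I}y_ia_i\Big)\notin P\Big)\le m^{-2}\]
for every $\cB''\su\cB'$, every $I\in\cB'$, and all integers $y_i$ with $|y_i|\le|\cB|^{1/2}/\log m$.
\end{lem}

\begin{proof}
Write $v_i=\pi(a_i)$, let $i$ range over the indices in the blocks of $\cB$, and let $\chi$ be a random character of $V'$. Fourier inversion for $\pi(X_\cB)/2$ gives $\rho\le\E\prod_ic(\chi(v_i))$. So the event $\mathcal E$ that $\sum_i\|\chi(v_i)\|^2\le K\log m$ has probability at least $\rho/2$. Define $\|v\|_*=\E[\|\chi(v)\|^2\mid\mathcal E]^{1/2}$, which satisfies the triangle inequality. By Lemma~\ref{lem:parseval}, the set $P=\{v:\|v\|_*\le1/10\}$ has size at most $8/\rho$.

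Give each block $I$ the weight $\sum_{i\in I}\|v_i\|_*^2$. The weights sum to at most $K\log m$. Let $\cB'$ consist of the $\lceil|\cB|/(\log m)^3\rceil$ lightest blocks. Each of these has weight $O((\log m)/|\cB|)$, so $\|\sum_{i\in I}y_iv_i\|_*\le1/20$ for $I$ and $y_i$ as in the statement. Their total weight is $O((\log m)^{-2})$. Lifting each $\chi(v_i)$ to $[-1/2,1/2]$ shows that $\E\|\pi(X_{\cB''})\|_*^2$ is at most this total weight. Also, changing $\xi_i$ changes $\|\pi(X_{\cB''})\|_*$ by at most $2\|v_i\|_*$. By the Azuma--Hoeffding inequality, $\|\pi(X_{\cB''})\|_*>1/20$ with probability at most $\exp(-\Omega((\log m)^2))\le m^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:low}]
Define $F\colon V\to\FF$ by $F(u,w)=Q(u)+w$. Regard $Q$ as a form on $V$, with associated symmetric bilinear form $\langle\cdot,\cdot\rangle$. By conditioning, it suffices to find a family $\cB$ such that $\Pr(F(x+X_\cB)=0)\lessapprox_m1/m$ for all $x\in V$.

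We construct $\cB$ together with linearly independent functionals $\lambda_1,\dots,\lambda_q$ on $V$. Start with all $m$ blocks and $q=0$. Suppose that there are a functional $\lambda$ outside the span of $\lambda_1,\dots,\lambda_q$ and a family $\cB^*\su\cB$ with $|\cB^*|\ge|\cB|/3$, such that $\rho(\lambda(X_{\cB^*}))\ge m^{-10^{q+1}}$. Then set $\lambda_{q+1}=\lambda$, apply Lemma~\ref{lem:step} to $\lambda$ and $\cB^*$, and replace $\cB$ by the resulting family. This process stops with $q\le4$ and $|\cB|\ge m/(\log m)^{13}$. Let $\pi=(\lambda_1,\dots,\lambda_q)\colon V\to\FF^q$, let $U=\ker\pi$, and let $\delta=m^{-10^{q+1}}$. Let $P\su\FF^q$ be the product of the sets provided by Lemma~\ref{lem:step}. Then the following hold.
\begin{itemize}
\item[(i)] We have $|P|\le m^{-2}/\delta$ and $\Pr(\pi(X_\cB)\notin P)\le4m^{-2}$.
\item[(ii)] If a functional $\lambda$ does not vanish on $U$, then $\rho(\lambda(X_{\cB^*}))<\delta$ for all $\cB^*\su\cB$ with $|\cB^*|\ge|\cB|/3$.
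\end{itemize}

First suppose that $Q(u)\ne0$ for some $u\in U$. Split $\cB$ into two nearly equal parts, write $X_\cB=X_1+X_2$ accordingly, and let $X_1'$ be an independent copy of $X_1$. By the Cauchy--Schwarz inequality,
\[\Pr(F(x+X_\cB)=0)^2\le\Pr\big(F(x+X_1+X_2)=F(x+X_1'+X_2)\big).\]
Given $X_1$ and $X_1'$, the last event prescribes the value of $\langle X_1-X_1',X_2\rangle$. By (ii), we have $\langle X_1-X_1',u\rangle\ne0$ with probability at least $1-\delta$, and in that case (ii) applies to the functional $\langle X_1-X_1',\cdot\rangle$. So the right-hand side is at most $2\delta\le2m^{-10}$, and we are done.

We may therefore assume that $Q$ vanishes on $U$, so that $F$ is affine on each coset of $U$. Let $S$ be the set of $p\in\FF^q$ such that $F$ vanishes identically on $\pi^{-1}(p)$. For $p\notin S$, the zeros of $F$ in $\pi^{-1}(p)$ lie in a level set of a functional that does not vanish on $U$. Summing over $p\in\pi(x)+P$ and using (i) and (ii), we get
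\[\Pr(F(x+X_\cB)=0)\le\Pr(\pi(x+X_\cB)\in S)+5m^{-2}.\]

By (i), we have $\rho(\pi(X_\cB))\ge\delta\ge m^{-K}$, and passing to a subfamily cannot decrease this quantity. Let $J=\lceil\log\log m\rceil$, and apply Lemma~\ref{lem:step} repeatedly with the map $\pi$, to obtain families $\cB=\cB_0\supseteq\cB_1\supseteq\dots\supseteq\cB_J$. Each has size at least $m\exp(-O((\log\log m)^2))$. The numbers $\rho_j=\rho(\pi(X_{\cB_j}))$ lie in $[m^{-K},1]$, so for some $j<J$ we have $\rho_{j+1}/\rho_j\le m^{K/J}\lessapprox_m1$.

Let $P_j$ be the set that Lemma~\ref{lem:step} provided together with $\cB_{j+1}$, so that $|P_j|\le8/\rho_j$. Fix a block $I\in\cB_{j+1}$, and let $N=\lfloor|\cB_j|^{1/2}/\log m\rfloor$. Let $Y=\sum_{i\in I}y_ia_i$, where the $y_i$ are uniformly random integers in $[-N,N]$, independent of each other and of $\xi$. For any $x'\in V$, the polynomial $F(x'+Y)$ in the variables $y_i$ has degree-two part equivalent to $Q$ over $\FF$. So Lemma~\ref{lem:count} shows that $\Pr(p+\pi(Y)\in S)\lessapprox_m N^{-2}$ for every $p\in\FF^q$. Hence, for all $x'\in V$,
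\begin{align*}
\Pr(\pi(x'+X_{\cB_{j+1}})\in S)&\le m^{-2}+\sum_{p\in P_j}\Pr\big(\pi(X_{\cB_{j+1}})=p+\pi(Y)\text{ and }\pi(x')+p+\pi(Y)\in S\big)\\
&\lessapprox_m m^{-2}+|P_j|\,\rho_{j+1}\,N^{-2}\lessapprox_m1/m.
\end{align*}
Conditioning on the signs outside $\cB_{j+1}$ gives the same bound for $\Pr(\pi(x+X_\cB)\in S)$.
\end{proof}

\section{Finding a nearby symmetric matrix of low rank}\label{sec:close}

It remains to prove Lemma~\ref{lem:close}. Related results on symmetric low-rank approximation appear in \cite[Lemma~5.5]{KS20} and in \cite{JKSW}. As in \cite{KS20}, we first approximate the rows of $A$ without regard to symmetry. We then show that the approximating matrix is already symmetric, and has bounded entries, outside a few rows and columns.

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Remove from $[n]$ a maximal family of disjoint $m$-independent sets of size $r$. This removes fewer than $rm$ indices, and we let $V_0$ be the rest. Let $I$ be a maximal $m$-independent subset of $V_0$ (possibly empty), so $|I|<r$. For each $i\in V_0\setminus I$, some nontrivial combination of the rows in $I\cup\{i\}$ has at most $m$ nonzero entries, and row $i$ must appear in it. So every row indexed by $V_0$ differs in at most $m$ entries from a vector in the span of the rows in $I$. These vectors give a matrix $B\in\FF^{V_0\times V_0}$ of rank less than $r$ such that each row of $A[V_0,V_0]-B$ has at most $m$ nonzero entries.

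Define a graph on $V_0$, with loops allowed, by joining $i$ and $j$ whenever $B_{ij}\ne A_{ij}$ or $B_{ji}\ne A_{ji}$. Any $s$ vertices span at most $ms$ edges. So among any $p$ disjoint edges, at most $2mp$ pairs are joined by an edge. By Tur\'an's theorem, we can select at least $p/(4m+1)$ of them so that no two are joined. Call such a selection \emph{induced}.

Call an edge $ij$ \emph{asymmetric} if $B_{ij}\ne B_{ji}$, and \emph{heavy} if $\max(|B_{ij}|,|B_{ji}|)>r|A|$. Any pair $i,j$ with one of these properties is indeed an edge. An induced selection of $2r$ asymmetric edges would give a nonsingular diagonal $2r\times2r$ submatrix of $B-B^T$. An induced selection of $r$ heavy edges would give an $r\times r$ submatrix of $B$ whose diagonal entries exceed $r|A|$ in absolute value, and whose other entries are entries of $A$. This submatrix is strictly diagonally dominant, and so nonsingular. Both are impossible, as $B$ has rank less than $r$.

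Hence a maximal family of disjoint edges that are asymmetric or heavy has size $O(m)$. Delete its vertices from $V_0$ to obtain $V$, and take $L=B[V,V]$.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

For $b=\eps n$, the only rank at which Theorem~\ref{thm:rank} leaves the order of magnitude open is $r=3$. By the second example in Section~\ref{sec:sharp}, the right threshold lies between $(\log n)/n$ and $n^{-1+O(1/\log\log n)}$. We expect the lower bound to be the truth.

\begin{conjecture}
In the case $r=3$ of Theorem~\ref{thm:rank}, it suffices to assume that $\rho(f(\xi))>C(\log b)/b$.
\end{conjecture}

This would imply that a quadratic polynomial in three variables with nondegenerate degree-two part has $O(N\log N)$ integer zeros in $[-N,N]^3$, uniformly in its coefficients. So a proof would at least need to improve on the use of the divisor bound in Lemma~\ref{lem:count}.

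Our results concern degree two only. For higher degrees, Costello's original conjecture was disproved by Kwan, Sah and Sawhney in an appendix to \cite{JKSW}, and corrected versions are proposed in \cite{GK,JKSW}. It would be interesting to know whether a reduction like the one in Section~\ref{sec:reduce} can turn those conjectures into questions about a bounded number of variables.

\end{document}
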